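\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{que}[lem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sD}{\mathsf{D}}

\title{Finite Reconstruction Fails For The Quantum Cohomology Of A Fano Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In \cite{KM}, Kontsevich and Manin proved that the WDVV equations reconstruct all genus zero Gromov--Witten invariants of a smooth projective variety from its $3$-point invariants, provided that the cohomology ring is generated by divisor classes. A Fano manifold has non-zero $3$-point invariants in only finitely many degrees, so in this case finitely many numbers determine the whole quantum cohomology. This raised the question whether finitely many numbers suffice for every Fano manifold, whatever its cohomology ring. We show that they do not. We give a Fano manifold of Picard rank one for which the WDVV equations leave one invariant completely free in every degree.

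Let $Y$ be a Fano manifold of dimension $n$, and put $\deg a=k/2$ for $a\in H^k(Y,\C)$. A {\it genus zero system} on $Y$ is a collection of supersymmetric multilinear forms $\langle a_1,\ldots,a_k\rangle_\beta$ on $H^*(Y,\C)$, one for each $k\geq0$ and each non-zero effective class $\beta$, with the following properties.
\begin{itemize}
\item[(A1)] $\langle a_1,\ldots,a_k\rangle_\beta=0$ unless $\sum_i(\deg a_i-1)=n-3+c_1(Y)\cdot\beta$.
\item[(A2)] $\langle 1,a_1,\ldots,a_k\rangle_\beta=0$, and $\langle h,a_1,\ldots,a_k\rangle_\beta=(h\cdot\beta)\langle a_1,\ldots,a_k\rangle_\beta$ for $h\in H^2(Y,\C)$.
\item[(A3)] The potential
\[ \frac16\int_Y t^3+\sum_{\beta,k}\frac{q^\beta}{k!}\langle t,\ldots,t\rangle_\beta,\qquad t\in H^*(Y,\C), \]
satisfies the WDVV equations. That is, its third derivatives and the Poincar\'e pairing define an associative product.
\end{itemize}
These are the genus zero axioms of \cite{KM} in numerical form. The Gromov--Witten invariants form such a system.

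\begin{que}\label{que:main}
Does every Fano manifold have a finite set of genus zero Gromov--Witten invariants such that the only genus zero system taking these values is the Gromov--Witten system?
\end{que}

Let $X$ be a smooth transverse intersection of the Grassmannian $G=Gr(2,10)$ with five Pl\"ucker hyperplanes. It has dimension $11$ and Picard rank one, and $c_1(X)=5H$ for the hyperplane class $H$. Curve classes are given by their degree $d$. Let $\sigma\in H^4(X)$ be the restriction of the Schubert class $\sigma_{1,1}$. Our result is the following.

\begin{thm}\label{thm:main}
For any complex numbers $N_1,N_2,\ldots$ there is exactly one genus zero system on $X$ whose $2$-point numbers are the Gromov--Witten invariants and which satisfies
\[ \langle\,\underbrace{\sigma,\ldots,\sigma}_{5d+8}\,\rangle_d=N_d\qquad\mbox{for all } d\geq1. \]
It is defined over $\mathbb{Q}$ if all $N_d$ are rational. If $N_d$ is the Gromov--Witten invariant for all $d\leq d_0$, then the system agrees with the Gromov--Witten system in all degrees $d\leq d_0$, and on all numbers with fewer than $5d_0+13$ insertions. In particular, Question~\ref{que:main} has a negative answer.
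\end{thm}
{\bf Remark}: {\it

(1) Taking $d_0=0$, we see that all these systems have the same small quantum cohomology ring as $X$.

(2) The systems are defined on the full cohomology, odd classes included. Each of them is invariant under the symplectic group of $H^{11}(X)$. So the answer stays negative if one adds monodromy invariance, or compatibility with the Hodge structure, to the axioms.

(3) The theorem is about what the genus zero axioms imply. It does not say that the true invariants cannot be computed by other means. We do not treat relations coming from higher genus, and we do not know the smallest dimension in which a counterexample exists.
}

\medskip
The theorem is deduced in section~\ref{sec:systems} from Propositions~\ref{pro:reduce}, \ref{pro:normal} and \ref{pro:block}. The argument runs as follows. Small quantum multiplication by $c_1(X)$ has $20$ simple non-zero eigenvalues. Its generalized kernel $V_0$ is the sum of $H^{11}(X)$ and an even space of dimension $4$. Solutions of the WDVV equations on $H^*(X)$ with the given $2$-point numbers correspond to solutions on $V_0$. We compute the quantum connection on $V_0$ and find the grading of a Calabi--Yau threefold with $b_2=1$. Two WDVV equations, in which the direction of the Euler field is inserted twice, then force the potential on $V_0$ to be a fixed cubic plus a function $F$ of one variable. For such a potential the remaining equations hold identically, so $F$ can be varied. Since $X$ has Picard rank one, homogeneity alone shows that a variation of high order satisfies the divisor axiom and lives in high degree.

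The results on Question~\ref{que:main} known to us are all positive. Besides the case treated in \cite{KM}, the answer is yes when the small quantum ring at some value of $q$ is generated by divisor classes, by the unfolding theorem of Hertling and Manin \cite{HM}. Related reconstruction theorems are in \cite{BM} and \cite{Ro}. Hu \cite{Hu} studied Fano complete intersections in projective space, adding monodromy invariance to the axioms. The manifold $X$ is the Fano elevenfold of Segal and Thomas \cite{ST}, who showed that for general hyperplanes its derived category contains that of a quintic threefold. This explains why a Calabi--Yau factor should appear, but their theorem is not used below.

Several of our tools are due to others. The description of Frobenius manifolds by fundamental solutions goes back to Dubrovin \cite{Du} and Barannikov \cite{Ba}, and the action of the loop group on them to Givental \cite{Gi}. Splitting along the eigenvalues of the Euler field is the spectral decomposition of \cite{HYZZ} and \cite{KKPY}. We prove the version we need, since we must also put the pieces back together, with their pairing and symmetry. The device of inserting the Euler field twice in the WDVV equation was used by Liu and Tian \cite{LT}.

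Section~\ref{sec:germs} contains the general reduction to the generalized kernel. In section~\ref{sec:X} we compute the quantum connection of $X$ on this kernel. In section~\ref{sec:block} we solve the WDVV equations there, and in section~\ref{sec:systems} we return to genus zero systems.

\section{Frobenius germs and unfoldings of a connection}
\label{sec:germs}

\subsection{Notation and conventions}

Vector spaces are finite dimensional complex super vector spaces. Signs follow the Koszul rule and are suppressed. The space $V$ carries an even non-degenerate supersymmetric form $\eta$, and $*$ denotes the adjoint. We write $\mathcal{O}$ for a ring of formal power series in finitely many even and odd variables, and $\m$ for its maximal ideal. Elements of $\m^r$ are said to have order at least $r$. Laurent series in $z$ over $\mathcal{O}$ are taken in the $\m$-adic completion of $\mathcal{O}((z))$.

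For $f,f'\in V((z))$ put $(f,f')=\eta(f(-z),f'(z))$. An even operator $R(z)$ is {\it unitary} if $R(-z)^*R(z)=1$. A {\it connection} on $V$ is an even operator
\[ \nabla=z\partial_z-U/z+A(z),\qquad U\in\End V,\quad A(z)\in\End V[[z]], \]
such that $z\partial_z(f,f')=(\nabla f,f')+(f,\nabla f')$. In particular $U^*=U$. We call $\nabla$ {\it normal} if $A(z)$ is a constant $\mu$, and then $\mu^*=-\mu$.

Let $\nabla$ be normal, and let $e$ be an even vector with $\mu e=-\frac n2e$. A {\it Frobenius germ of type $(\nabla,e)$} is an even series $\Phi\in\C[[V]]$ of order at least $3$ with two properties. First, $\eta(a\circ b,c)=\partial_a\partial_b\partial_c\Phi$ defines an associative product with unit $e$. Second,
\begin{equation}\label{eqn:Euler}
E\Phi=(3-n)\Phi+\tfrac12\eta(Ut,t),\qquad E=Ue+\left(1-\tfrac n2-\mu\right)t .
\end{equation}
The vector field $E$ is the {\it Euler field}.

\subsection{Unfoldings}

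An {\it unfolding} of a connection $\nabla$ over $\mathcal{O}$ is an even series
\[ L=1+M/z+O(z^{-2})\in(\End V\otimes\mathcal{O})[[z^{-1}]] \]
which is $1$ modulo $\m$, is polynomial in $z^{-1}$ modulo each power of $\m$, and satisfies:
\begin{itemize}
\item[(U1)] $L$ is unitary;
\item[(U2)] $zL^{-1}dL$ is regular at $z=0$, or equivalently $z\,dL=L\,dM$;
\item[(U3)] $L^{-1}\nabla L-z\partial_z$ has at most a simple pole at $z=0$.
\end{itemize}
Here $d$ is the differential of $\mathcal{O}$. By (U2), $M$ determines $L$, and the partial derivatives $C_a=\partial_aM$ commute with each other.

Given an even vector $e$, we call $L$ {\it $e$-versal} if $t=Me$ is an isomorphism from the base to the formal neighbourhood of $0$ in $V$. We identify versal unfoldings which differ by a change of coordinates on the base. In the coordinates $t$ we have $C_ae=a$ for $a\in V$.

\begin{lem}\label{lem:dictionary}
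Let $\nabla$ be normal and $\mu e=-\frac n2e$. The formula $\eta(Ma,b)=\partial_a\partial_b\Phi$ gives a bijection between Frobenius germs of type $(\nabla,e)$ and $e$-versal unfoldings of $\nabla$.
\end{lem}
{\bf Proof}: Suppose that $L$ satisfies (U2), and write $L^{-1}\nabla L=z\partial_z+\sum_{j\geq0}K_jz^{-j}$. Expanding, we find $K_0=\mu$ and $K_1=-U_t$, where
\[ U_t=U+M+[M,\mu]. \]
By (U2), $\partial_aK_{j+1}=[K_j,C_a]$ for $j\geq1$. Also $K_j$ vanishes at the origin for $j\geq2$. So (U3) holds if and only if $U_t$ commutes with every $C_a$. On the other hand, if $M$ is the Hessian of $\Phi$, then the second derivative of (\ref{eqn:Euler}) is the equation $E\circ{}=U_t$. It is equivalent to (\ref{eqn:Euler}), both sides of which have order at least $2$.

Given $\Phi$, we have $C_a=a\circ{}$ and $Me=t$. Associativity makes (U2) integrable. Its solution is unitary because the $C_a$ are self-adjoint, and (U3) holds because $U_t=E\circ{}$.

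Conversely, let $L$ be $e$-versal. By (U1), $M$ is self-adjoint. Since $C_ab=C_aC_be$, the tensor $\eta(C_ab,c)$ is totally symmetric. Hence $M$ is the Hessian of a unique $\Phi\in\m^3$, and $a\circ b=C_ab$ is associative with unit $e$. By (U3), $U_t$ is multiplication by $U_te$, and $U_te=E$. $\Box$

\begin{lem}\label{lem:gauge}
Let $R\in\End V[[z]]$ be unitary with $R(0)=1$, and let $\nabla'=R^{-1}\nabla R$. For each unfolding $L'$ of $\nabla'$ there is a unique factorization
\[ RL'=L\widetilde R,\qquad L=1+O(z^{-1}),\quad L\equiv1\bmod\m,\quad \widetilde R\mbox{ regular at }z=0 . \]
The map $L'\mapsto L$ is a bijection onto the unfoldings of $\nabla$. If $k\geq1$ and $L_2'-L_1'\equiv\Delta/z$ modulo $\m^{k+1}$, with $\Delta\in\End V\otimes\m^k$, then also $L_2-L_1\equiv\Delta/z$ modulo $\m^{k+1}$. In particular $M\equiv M'$ modulo $\m^2$, so $e$-versality is preserved.
\end{lem}
{\bf Proof}: We construct the factorization order by order, starting from $L\equiv1$ and $\widetilde R\equiv R$ modulo $\m$. An error $W$ of order $k$ is removed modulo $\m^{k+1}$ by solving $\delta L\,R+\delta\widetilde R=W$. The only solution has $\delta L$ equal to the polar part of $WR^{-1}$. For $W=R\Delta/z$ this polar part is $\Delta/z$, which proves the assertion on $L_2-L_1$. Taking $L_1'=1$ and $k=1$ gives $M\equiv M'$.

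Now $L=RL'\widetilde R^{-1}$. So $L(-z)^*L(z)$ is regular at $z=0$, and being of the form $1+O(z^{-1})$ it equals $1$. Conditions (U2) and (U3) follow from
\[ zL^{-1}dL=\widetilde R\,dM'\,\widetilde R^{-1}+z\widetilde R\,d(\widetilde R^{-1}),\qquad
L^{-1}\nabla L=\widetilde R\,(L'^{-1}\nabla'L')\,\widetilde R^{-1}. \]
The inverse map is defined by $R^{-1}$. $\Box$

\subsection{Splitting along the eigenvalues of $U$}

\begin{lem}\label{lem:split}
Let $V=\bigoplus V_i$, where the $V_i$ are $U$-invariant and have disjoint spectra.

(1) There is a canonical unitary $R\in\End V[[z]]$ with $R(0)=1$ such that $R^{-1}\nabla R=\bigoplus\nabla_i$, where $\nabla_i$ is a connection on $V_i$.

(2) Let $e=\sum e_i$ with $e_i\in V_i$. The $e$-versal unfoldings of $\bigoplus\nabla_i$ are exactly the sums $\bigoplus L_i(t_i)$, where $t_i\in V_i$ and $L_i$ is an $e_i$-versal unfolding of $\nabla_i$.

(3) If $V$ is even and $U$ has simple spectrum, then $\nabla$ has at most one $e$-versal unfolding.
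\end{lem}
{\bf Proof}: The $V_i$ are mutually orthogonal, and $\mathrm{ad}\,U$ is invertible on off-diagonal block matrices.

(1) We solve $\nabla R=R\,(z\partial_z-U/z+A'(z))$ with $R=1+\sum_{k\geq1}R_kz^k$, all $R_k$ off-diagonal, and $A'$ block diagonal. The coefficient of $z^k$ expresses $[U,R_{k+1}]+A'_k$ through earlier terms, so there is a unique solution. The series $\Gamma=R(-z)^*R(z)$ satisfies
\[ z\partial_z\Gamma=[U,\Gamma]/z+A'(-z)^*\Gamma+\Gamma A'(z). \]
The lowest off-diagonal coefficient of $\Gamma$ would therefore commute with $U$, so $\Gamma$ is block diagonal. Replace $R$ by $R\Gamma^{-1/2}$.

(2) Let $L$ be an unfolding whose off-diagonal part $W$ has order at least $k\geq1$. Modulo $\m^{k+1}$, the off-diagonal part of $L^{-1}(\bigoplus\nabla_i)L$ is $z\partial_zW+[A-U/z,W]$, where $A$ is now block diagonal. If $W_jz^{-j}$ were the most singular non-zero term of $W$ modulo $\m^{k+1}$, we would get the non-zero term $-[U,W_j]z^{-j-1}$. Since $j\geq1$, this contradicts (U3). Hence $L=\bigoplus L_i$.

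Suppose that $L$ is versal, and use the coordinates $t_i=M_ie_i$. For $a\in V_j$ with $j\neq i$ we have $(\partial_aM_i)e_i=0$. For $b\in V_i$ we have $(\partial_bM_i)e_i=b$. These two operators commute, so $\partial_aM_i=0$. Thus $L_i$ depends only on $t_i$. The converse is clear.

(3) By Lemma~\ref{lem:gauge} and parts (1) and (2), we may assume that $\dim V=1$. Then $t=Me$ determines $M$. $\Box$

\medskip
A {\it symmetry} of $(\nabla,e)$ is an operator $\gamma f(z)=g\,f(\omega z)$ commuting with $\nabla$, where $\omega\in\C^*$ and $g\in GL(V)$ is even, with $ge=e$ and $\eta(ga,gb)=\kappa\,\eta(a,b)$ for a constant $\kappa$. It acts on $e$-versal unfoldings by $L\mapsto\gamma L\gamma^{-1}$. This sends $M$ to $\omega^{-1}gMg^{-1}$ and $t$ to $\omega^{-1}gt$. So the unfolding of a Frobenius germ $\Phi$ is fixed by $\gamma$ exactly when
\begin{equation}\label{eqn:invariant}
\Phi(\omega^{-1}gt)=\kappa\,\omega^{-3}\,\Phi(t),
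\end{equation}
and we then call $\Phi$ {\it invariant}. Since $gUg^{-1}=\omega U$, the map $g$ preserves the generalized kernel $V_0$ of $U$ and the sum $V_1$ of the other generalized eigenspaces. For this decomposition, the series $R$ of Lemma~\ref{lem:split} (1) commutes with $\gamma$ by uniqueness. Let $P:V\to V_0$ be the projection along $V_1$.

\begin{pro}\label{pro:reduce}
Suppose that a Frobenius germ of type $(\nabla,e)$ exists, that $V_1$ is even, and that $U$ has simple spectrum on $V_1$. Let $R\in\End V[[z]]$ be unitary with $R(0)=1$ and $R^{-1}\nabla R=\nabla_0\oplus\nabla_1$. Assume that $\nabla_0=z\partial_z+\mu_0-U/z$ is normal and that $e_0=Pe$ is an eigenvector of $\mu_0$. Then there is a bijection $\Phi\mapsto\Phi^0$ from Frobenius germs of type $(\nabla,e)$ to Frobenius germs of type $(\nabla_0,e_0)$, with the following properties.

(1) At the origin, $P$ is a homomorphism from the algebra of $\Phi$ to that of $\Phi^0$.

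(2) If $\Psi^0-\Phi^0\equiv\delta$ modulo $\m^{r+1}$, with $\delta$ a homogeneous polynomial of degree $r\geq3$, then $\Psi-\Phi\equiv\delta(Pt)$ modulo $\m^{r+1}$.

(3) If a symmetry $\gamma$ commutes with $R$, then $\Phi$ is invariant if and only if $\Phi^0$ is.
\end{pro}
{\bf Proof}: By the three lemmas, germs of type $(\nabla,e)$ correspond to pairs $(L_0,L_1)$ of versal unfoldings of $\nabla_0$ and $\nabla_1$. There is exactly one $L_1$, and $L_0$ corresponds to a germ $\Phi^0$. This defines the bijection. All steps commute with conjugation by $\gamma$, which gives (3). Part (1) holds because the operators $C_a$ at the origin are not changed by Lemma~\ref{lem:gauge}.

For (2), work on the common base $V_0\oplus V_1$, with coordinates $\tau$. Let $\Delta$ be the Hessian of $\delta(P\tau)$. By (U2), the two unfoldings $L_0\oplus L_1$ differ by $\Delta/z$ modulo $\m^{r-1}$. By Lemma~\ref{lem:gauge}, so do the two unfoldings of $\nabla$. The unit axiom gives $\partial_{e_0}\delta=0$, so $\Delta e=0$. Hence the two coordinate systems $t=Me$ agree modulo $\m^{r-1}$, and both equal $\tau$ modulo $\m^2$. It follows that the Hessian of $\Psi-\Phi$ equals that of $\delta(Pt)$ modulo $\m^{r-1}$. $\Box$

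\section{The quantum connection of $X$}
\label{sec:X}

From now on $V=H^*(X,\C)$ with the Poincar\'e pairing, and
\[ \nabla=z\partial_z+\mu-U/z,\qquad \mu=\deg-\tfrac{11}2,\qquad U=5H\star|_{q=1}, \]
where $\star$ is the small quantum product. By the Lefschetz theorems, the even Betti numbers of $X$ are $1,1,2,2,3,3,3,3,2,2,1,1$, with sum $24$. All even classes are restricted from $G$, and the odd cohomology is $H^{11}(X)$. For degree reasons $U$ and $\mu$ vanish on $H^{11}(X)$.

Put $\omega=e^{2\pi i/5}$ and $g=e^{2\pi i\deg/5}$. Then $\gamma f(z)=gf(\omega z)$ is a symmetry of $(\nabla,1)$ with $\kappa=\omega^{11}$. We say that $v$ has {\it class} $k$ if $gv=e^{2\pi ik/5}v$.

\subsection{Relations from the quantum Lefschetz theorem}

For $Y=G$ or $X$, define $S^Y=\sum_{d\geq0}q^dS^Y_d$ by $S_0^Y=1$ and
\[ \int_Y(S_d^Ya)\,b=\Big\langle a,\frac{b}{z-\psi}\Big\rangle^{\GW}_d\qquad(d\geq1). \]
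Let $D=zq\partial_q+H\cup{}$. The quantum differential equation reads $D(S^Ya)=S^Y(H\star a)$. On $G$, the quantum Pieri rule \cite{Be} says that $H\star a=Ha+q\rho(a)$, where $\rho(\sigma_{8,j})=\sigma_{j-1,0}$ for $j\geq1$ and $\rho$ kills the other Schubert classes. For $a\in H^*(G)$ put
\[ I_a=\sum_{d\geq0}q^d\prod_{k=1}^d(H+kz)^5\,S^G_da . \]
From $(H+dz)S_d^Ga=S_d^G(Ha)+S_{d-1}^G\rho(a)$ we get
\begin{equation}\label{eqn:Pieri}
DI_a=I_{Ha}+D^5\big(qI_{\rho(a)}\big).
\end{equation}

Let $i:X\to G$ be the inclusion, and let $\sum q^dJ_d(\tau,z)=z+\tau+O(z^{-1})$ be the big $J$-function of $G$. The quantum Lefschetz theorem (\cite[Theorem 2]{CG} together with \cite[Theorem 1.1]{Co}) says that
\[ I(\tau,z)=\sum_dq^d\prod_{k=1}^d(H+kz)^5\,i^*J_d(\tau,z),\qquad\tau\in H^*(G), \]
lies on Givental's cone of $X$ after $z\mapsto-z$. Give $z$ degree $1$ and $q$ degree $5$. By homogeneity $I(0,z)=z+O(z^{-1})$, so $I(0,z)$ is the $J$-function of $X$ at the origin. The tangent space of the cone at this point is $S^X\big(V[z][[q]]\big)$, up to the same change of sign (cf. \cite{Gi}). It contains $\partial_aI(0,z)=i^*I_a$. Therefore
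\[ i^*I_a=S^Xm_a,\qquad m_a\in\cQ:=H^{\rm even}(X)[q,z], \]
where $m_a$ is homogeneous of degree $\deg a$ and $m_a\equiv i^*a$ modulo $q$. So the $m_a$ generate $\cQ$ over $\C[q,z]$, and $m_a=i^*a$ when $\deg a<5$. Under $S^X$, the operator $D$ corresponds to $zq\partial_q+H\star{}$ on $\cQ$, which we also call $D$.

Write $y_j$ for $I_{\sigma_{j,j}}$, and also for $m_{\sigma_{j,j}}$, where $0\leq j\leq8$. Put
\[ p_l(j)=\sum_{0\leq k\leq l/2}(-1)^k\binom{l-k}{k}D^{l-2k}y_{j+k},\qquad u_l=q\,p_l(0). \]
We have $p_{l+1}(j)=Dp_l(j)-p_{l-1}(j+1)$, with $p_{-1}=0$. So (\ref{eqn:Pieri}) gives $I_{\sigma_{j+l,j}}=p_l(j)$ for $j+l\leq8$. For $a=\sigma_{8,j}$ it gives $p_{9-j}(j)=D^5u_{j-1}$, with $u_{-1}=0$. Written out, these nine relations are
\begin{align*}
(R_0)&& D^9y_0-8D^7y_1+21D^5y_2-20D^3y_3+5Dy_4&=0,\\
(R_1)&& D^8y_1-7D^6y_2+15D^4y_3-10D^2y_4+y_5&=D^5u_0,\\
(R_2)&& D^7y_2-6D^5y_3+10D^3y_4-4Dy_5&=D^5u_1,\\
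(R_3)&& D^6y_3-5D^4y_4+6D^2y_5-y_6&=D^5u_2,\\
(R_4)&& D^5y_4-4D^3y_5+3Dy_6&=D^5u_3,\\
(R_5)&& D^4y_5-3D^2y_6+y_7&=D^5u_4,\\
(R_6)&& D^3y_6-2Dy_7&=D^5u_5,\\
(R_7)&& D^2y_7-y_8&=D^5u_6,\\
(R_8)&& Dy_8&=D^5u_7.
\end{align*}

\begin{lem}\label{lem:relations}
Let $\xi=Du_0+25y_3-35D^2y_2+15D^4y_1-2D^6y_0$. In $\cQ$ we have
\begin{equation}\label{eqn:y45}
5y_4=D^2(20y_3-21D^2y_2+8D^4y_1-D^6y_0),\qquad y_5=D^4\xi,
\end{equation}
and
\begin{align*}
(a)\quad& q(5D+4z)y_0=-66y_3+99D^2y_2-44D^4y_1+6D^6y_0,\\
(b)\quad& q\big[-(5D+3z)y_1+(4D+3z)D^2y_0\big]=3D^2y_3-14y_4+14D^2\xi,\\
(c)\quad& q\big[(5D+2z)y_2-(10D+6z)D^2y_1+(3D+2z)D^4y_0\big]\\
&\qquad=5D^3u_2-5D^4y_3+25D^2y_4-28y_5,\\
(d)\quad& q\big[-(5D+z)y_3+(16D+6z)D^2y_2-(11D+5z)D^4y_1+(2D+z)D^6y_0\big]\\
&\qquad=D^3u_4-D^2y_5+3y_6 .
\end{align*}
\end{lem}
{\bf Proof}: We first note a cancellation rule. Let $\Xi=\sum q^d\Xi_d$ have coefficients in $H^*(G)[z^{\pm1}]$, and suppose that $D^5\Xi=0$. Then $\Xi_d=0$ for $d\geq1$, since $H+dz$ is invertible, and $H^5\Xi_0=0$. Since $\int_Xi^*(\Xi_0b)=\int_GH^5\Xi_0b$ and all even classes of $X$ come from $G$, Poincar\'e duality gives $i^*\Xi=0$.

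This rule and $(R_0)$ give the formula for $y_4$. The remaining substitutions are made on $G$, before restricting to $X$. Substituting $(R_0)$ in $(R_1)$ gives $y_5=D^4\xi$. Since $Dq=q(D+z)$, the left hand sides of $(a)$--$(d)$ are
\[ 4Du_0+u_1,\qquad 3Du_2+u_3,\qquad 2Du_4+u_5,\qquad Du_6+u_7 . \]
Substituting $(R_0)$ and $y_5=D^4\xi$ in $(R_2)$ gives $D^5$ applied to $(a)$. Substituting $(R_3)$ and then $y_5=D^4\xi$ in $(R_4)$ gives $D^5$ applied to $(b)$. Substituting $(R_5)$ and then $(R_3)$ in $(R_6)$ gives $D^5$ applied to $(c)$. Substituting $(R_7)$ and then $(R_5)$ in $(R_8)$ gives $D^5$ applied to $(d)$. Now apply the cancellation rule. $\Box$

\subsection{The eigenvalues of $U$}

Setting $z=0$ and $q=1$ turns $\cQ$ into $H^{\rm even}(X)$ and $D$ into $U/5$. Let $B$ be the even part of $V_0$, so that $V_0=B\oplus H^{11}(X)$. Let $e_j\in B$ be the projection of $y_j|_{z=0,\,q=1}$. It has class $2j$, and
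\[ e_0=P1,\qquad e_1=P\sigma,\qquad e_2=P(\sigma^2). \]

\begin{lem}\label{lem:spectrum}
$U$ has $20$ non-zero eigenvalues, all simple. The vectors $e_0,e_1,e_2,e_3$ form a basis of $B$, and
\[ Ue_0=-66e_3,\qquad Ue_1=Ue_2=Ue_3=0 . \]
\end{lem}
{\bf Proof}: The eigenvalues of $H\star{}$ on $H^*(G)$ are the sums of two distinct roots of $x^{10}=-q$ (cf. \cite{SiT}). Hence
\[ \det(\lambda-H-q\rho)=\lambda^5\prod_{j=1}^4(\lambda^{10}-c_jq),\qquad c_j=(-1)^{j+1}\Big(2\cos\frac{j\pi}{10}\Big)^{10}. \]
The $c_j$ are distinct and non-zero. By (\ref{eqn:Pieri}), $H^{\rm even}(X)$ is a quotient of the $\C[D]$-module with square presentation matrix $D-H-D^5\rho$. The determinant of this matrix is $D^{25}\prod_j(D^5-c_j)$. So $U$ has at most $20$ non-zero eigenvalues, and they are simple.

On $B$ the operator $D$ is nilpotent, and $e_0,\ldots,e_8$ generate $B$ over $\C[D]$. By (\ref{eqn:y45}), $(R_3)$, $(R_5)$ and $(R_7)$, we have $e_4,e_7,e_8\in D^2B$ and $e_5,e_6\in D^4B$. So $e_0,\ldots,e_3$ already generate. Relations $(a)$--$(d)$ give
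\[ 5De_0+66e_3\in D^2B,\qquad De_1\in D^2B,\qquad De_2\in D^3B,\qquad De_3\in D^3B . \]
Thus $D^2e_j\in D^3B$ for $0\leq j\leq3$, which forces $D^2B=0$. The formulas for $Ue_j$ follow, and $e_0,\ldots,e_3$ span $B$ over $\C$. Since the even cohomology has dimension $24$, both bounds are attained. $\Box$

\medskip
Two vectors can pair non-trivially only if their classes add up to $11$ modulo $5$. So the only non-zero pairings on $B$ are $\eta_{03}=\eta(e_0,e_3)$ and $\eta_{12}=\eta(e_1,e_2)$. Neither vanishes, because $\eta$ is non-degenerate on $B$.

\subsection{A normal form on the generalized kernel}

Let $R'$ be the series given by Lemma~\ref{lem:split} (1) for $V=V_0\oplus V_1$. It is the identity on $H^{11}(X)$. Put $\widehat B=R'B[[z]]$ and $\Pi=R'PR'^{-1}$. The projector $\Pi$ commutes with $\nabla$ and $\gamma$. For $k\in\mathbb{Z}$, let $\Lambda_k$ be the space of $\gamma$-invariant elements of $z^{-k}\widehat B$, and put $\epsilon=z^5$.

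We have $\Lambda_{k-5}=\epsilon\Lambda_k$, and the leading coefficient identifies $\Lambda_k/\Lambda_{k-1}$ with the class $k$ part of $B$. By Lemma~\ref{lem:spectrum}, $U$ kills this part unless $5$ divides $k$. Therefore
\begin{equation}\label{eqn:stable}
\nabla\Lambda_k\subset\Lambda_k\qquad\mbox{if } k\not\equiv0\pmod 5 .
\end{equation}

For $m\in\cQ$ homogeneous of degree $k$, put $[m]=\Pi(z^{-k}m|_{q=1})\in\Lambda_k$. Homogeneity gives
\[ [zm]=[m],\qquad[qm]=\epsilon^{-1}[m],\qquad[Dm]=\sD[m],\qquad\mbox{where }\sD=-\tfrac15\big(\nabla+\tfrac{11}2\big). \]
Note that $\epsilon\sD=(\sD+1)\epsilon$. Define
\[ f_0=[y_0]\in\Lambda_0,\qquad f_3=\epsilon[y_3]\in\Lambda_1,\qquad f_1=[y_1]\in\Lambda_2,\qquad f_2=[y_2]\in\Lambda_4 . \]
Their leading coefficients are $e_0,e_3,e_1,e_2$. So they form a basis of $\Lambda_4/\epsilon\Lambda_4=\Lambda_4/\Lambda_{-1}$.

\begin{lem}\label{lem:residue}
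We have
\begin{align*}
\nabla f_0&\equiv-\tfrac32f_0+66f_3\pmod{\Lambda_{-1}},&\nabla f_3&\equiv\tfrac12f_3\pmod{\Lambda_{-1}},\\
\nabla f_1&\equiv-\tfrac52f_1\pmod{\Lambda_1},&\nabla f_2&\equiv-\tfrac72f_2\pmod{\Lambda_2}.
\end{align*}
\end{lem}
{\bf Proof}: By (\ref{eqn:stable}), (\ref{eqn:y45}) and $(R_3)$,
\[ [y_3],\,[y_4],\,[\xi],\,[y_5]\in\Lambda_6,\qquad[u_2],\,[y_6]\in\Lambda_7,\qquad[u_4]\in\Lambda_9 . \]
Apply $\epsilon[\,\cdot\,]$ to $(a)$--$(d)$ and use (\ref{eqn:stable}) again. We obtain, in this order,
\begin{gather*}
(5\sD+4)f_0+66f_3\in\Lambda_{-1},\qquad(5\sD+3)f_1\in\Lambda_1,\\
(5\sD+2)f_2\in\Lambda_2,\qquad(5\sD+1)[y_3]\in\Lambda_4 .
\end{gather*}
Multiplying the last relation by $\epsilon$ gives $(5\sD+6)f_3\in\Lambda_{-1}$. Now substitute $5\sD=-\nabla-\frac{11}2$. $\Box$

\begin{pro}\label{pro:normal}
There is a unitary $R\in\End V[[z]]$ with $R(0)=1$, commuting with $\gamma$, such that $R^{-1}\nabla R=\nabla_0\oplus\nabla_1$ and $\nabla_0=z\partial_z+\mu_0-U/z$, where
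\[ \mu_0e_j=\left(j-\tfrac32\right)e_j\quad(0\leq j\leq3),\qquad\mu_0|_{H^{11}(X)}=0 . \]
\end{pro}
{\bf Proof}: By Lemma~\ref{lem:residue}, $\nabla$ has the eigenvalues $-\frac32,-\frac52,-\frac72,\frac12$ on $\Lambda_4/\epsilon\Lambda_4$. On $\epsilon^k\Lambda_4/\epsilon^{k+1}\Lambda_4$ these are shifted by $5k$. Any two of them differ by less than $5$, so each eigenvector lifts to an exact eigenvector in $\Lambda_4$. We get $\phi_0,\phi_1,\phi_2,\phi_3$ with eigenvalues $\lambda_0,\ldots,\lambda_3=-\frac32,-\frac52,-\frac72,\frac12$ and
\[ \phi_0\in f_0-33f_3+\Lambda_{-1},\quad\phi_1\in f_1+\Lambda_1,\quad\phi_2\in f_2+\Lambda_2,\quad\phi_3\in f_3+\Lambda_{-1}. \]
Put
\[ w_0=\phi_0+33\phi_3,\qquad w_1=z^2\phi_1,\qquad w_2=z^4\phi_2,\qquad w_3=z\phi_3 . \]
Then $w_j\in\widehat B$, $w_j(0)=e_j$ and $\gamma w_j=\omega^{2j}w_j$. Moreover
\[ \nabla w_0=-\tfrac32w_0+66w_3/z,\qquad\nabla w_j=\left(j-\tfrac32\right)w_j\quad(j=1,2,3). \]
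Define $Re_j=w_j$, and $R=R'$ on $H^{11}(X)\oplus V_1$. It remains to check that $R$ is unitary.

The series $p(z)=(\phi_i,\phi_j)$ satisfies $z\partial_zp=(\lambda_i+\lambda_j)p$, so it is a multiple of $z^{\lambda_i+\lambda_j}$. Invariance under $\gamma$ gives $p(z)=\omega^{11}p(\omega z)$. So $p=0$ unless $\lambda_i+\lambda_j\equiv-1$ modulo $5$. This leaves only $(\phi_0,\phi_3)=c\,z^{-1}$ and $(\phi_1,\phi_2)=c'z^{-6}$, and the same pairs in reverse order. In particular $(\phi_3,\phi_0)=-c\,z^{-1}$, so $(w_0,w_0)=0$. Hence every $(w_i,w_j)$ is constant, and therefore equal to $\eta(e_i,e_j)$. $\Box$

\section{WDVV equations on the generalized kernel}
\label{sec:block}

Write a point of $V_0$ as $x=\sum_{j=0}^3x_je_j+\theta$ with $\theta\in H^{11}(X)$, and put $\partial_j=\partial/\partial x_j$ and $T=1+x_3/33$. For the type $(\nabla_0,e_0)$ we have $n=3$ and
\[ E=x_0\partial_0-x_2\partial_2-2T\partial_T-\tfrac12\theta\partial_\theta . \]
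For a series $F\in x_1^3\,\C[[x_1]]$ put
\[ \Phi_F=\tfrac12\eta_{03}x_0^2x_3+\eta_{12}x_0x_1x_2+\tfrac12x_0\,\eta(\theta,\theta)+F(x_1). \]
This series satisfies the unit axiom and (\ref{eqn:Euler}). Its product $\circ_F$ is graded, with $e_j$ in degree $j$ and $H^{11}(X)$ in degree $\frac32$, and
\[ e_1\circ_Fe_1=\frac{F'''}{\eta_{12}}\,e_2,\qquad e_1\circ_Fe_2=\frac{\eta_{12}}{\eta_{03}}\,e_3 . \]
Among triple products of basis vectors other than $e_0$, only that of $e_1,e_1,e_1$ can be non-zero. So $\circ_F$ is associative, and $\Phi_F$ is a Frobenius germ for every $F$. We now prove a converse.

\begin{pro}\label{pro:block}
The invariant Frobenius germs of type $(\nabla_0,e_0)$ which satisfy $e_1\circ e_1=e_2$ at the origin are exactly the $\Phi_F$ with
\[ F\in\tfrac16\eta_{12}x_1^3+x_1^8\,\C[[x_1^5]]. \]
\end{pro}
{\bf Proof}: Let $\Phi^0$ be such a germ, and let $K$ be the difference between $\Phi^0$ and the first three terms of $\Phi_F$. The unit axiom and (\ref{eqn:Euler}) give $\partial_0K=0$ and $EK=0$. So $K$ is a sum of constant multiples of terms
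\[ x_1^a\,x_2^b\,\theta^{(2c)}\,T^{-(b+c)/2}, \]
where $\theta^{(2c)}$ is a product of $2c$ odd coordinates. In this proof, the {\it order} of such a term means $a+b+2c$. It is at least $3$. The invariance (\ref{eqn:invariant}) says that
\[ a+3b+4c\equiv3\pmod5 . \]
The only solution of order $3$ is $x_1^3$. The solutions of order $4$ are $x_1^2x_2^2$, $x_1x_2\theta^{(2)}$ and $\theta^{(4)}$.

Write $K=F(x_1)+K^+$, where $K^+$ collects the terms with $b+c>0$. The congruence and the condition at the origin show that $F$ has the stated form. Suppose that $K^+\neq0$. Let $K_r$ be its part of lowest order $r$, so that $r\geq4$.

Define $\beta_{ij}$ by $e_i\circ e_j=e_i\circ_Fe_j+\beta_{ij}$, that is, $\eta(\beta_{ij},v)=\partial_i\partial_j\partial_vK^+$. At the origin $E=-66e_3$. We use the two WDVV equations
\[ \eta(e_1\circ e_j,\,e_3\circ e_3)=\eta(e_1\circ e_3,\,e_j\circ e_3),\qquad j=1,2 . \]
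They read
\begin{align}
\frac{F'''}{\eta_{12}}\,\partial_2\partial_3^2K^+&=\eta(\beta_{13},\beta_{13})-\eta(\beta_{11},\beta_{33}),\label{eqn:W1}\\
\frac{\eta_{12}}{\eta_{03}}\,\partial_3^3K^+&=\eta(\beta_{13},\beta_{23})-\eta(\beta_{12},\beta_{33}).\label{eqn:W2}
\end{align}
Since $\partial_0K^+=0$, the contractions on the right involve only the directions $x_1,x_2,\theta$. The derivative $\partial_3$ does not lower the order. So both right hand sides have order at least $2r-4$.

If $r\geq5$, the order $r$ part of (\ref{eqn:W2}) gives $\partial_3^3K_r=0$.

If $r=4$, the order $3$ part of (\ref{eqn:W1}) gives $\partial_2\partial_3^2K_4=0$, because $F'''(0)\neq0$. All terms of $K_4$ carry the factor $T^{-1}$, so $K_4$ does not involve $x_2$. By the list above, it does not involve $x_1$ either. Then the right hand side of (\ref{eqn:W2}) has order at least $5$, and again $\partial_3^3K_4=0$.

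But $\partial_3^3T^{-k/2}\neq0$ for every $k>0$. So in both cases $K_r=0$, a contradiction. Conversely, each $\Phi_F$ with $F$ as stated is invariant and satisfies the condition at the origin. $\Box$

\section{Genus zero systems on $X$}
\label{sec:systems}

Call a genus zero system on $X$ {\it admissible} if its $2$-point numbers are the Gromov--Witten invariants. By (A1), a non-zero number of degree $d$ has $\sum(\deg a_i-1)=5d+8$. In particular it has at least two insertions, and its degree is determined by the insertions. So an admissible system is determined by the series
\[ \Phi(t)=\frac16\int_Xt^3+\sum_{d\geq1}\sum_{k\geq3}\frac1{k!}\langle t,\ldots,t\rangle_d . \]
Let $\Phi^{\GW}$ be this series for the Gromov--Witten system.

\begin{lem}\label{lem:systems}
(1) The series of an admissible system is an invariant Frobenius germ of type $(\nabla,1)$.

(2) Let $\Phi$ be an invariant Frobenius germ of type $(\nabla,1)$, and suppose that $\Phi-\Phi^{\GW}$ has order at least $5d_0+13$ for some $d_0\geq0$. Then $\Phi$ is the series of an admissible system. This system agrees with the Gromov--Witten system in degrees $d\leq d_0$, and on all numbers with fewer than $5d_0+13$ insertions.
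\end{lem}
{\bf Proof}: Choose a homogeneous basis of $V$ containing $1$ and $H$, with coordinates $t_a$. Here $n=11$, and
\[ E=5\,\partial_H+\sum_a(1-\deg a)\,t_a\partial_a,\qquad
\eta(Ua,b)=5\int_XHab+5\sum_dd\,\langle a,b\rangle^{\GW}_d . \]
The invariance (\ref{eqn:invariant}) says that each monomial $t_{a_1}\cdots t_{a_k}$ of $\Phi$ has $\sum(\deg a_i-1)\in8+5\mathbb{Z}$. Part (1) now follows directly from (A1)--(A3).

For (2), put $\Psi=\Phi-\Phi^{\GW}$. It does not depend on the coordinate of $1$, and $(E+8)\Psi=0$. Therefore
\[ \Psi=\sum_mc_m\,m\,e^{d(m)t_H},\qquad d(m)=\frac15\Big(\sum_i(\deg a_i-1)-8\Big), \]
where $m=t_{a_1}\cdots t_{a_k}$ runs over monomials with all $\deg a_i\geq2$, and the $c_m$ are constants. Suppose that $c_m\neq0$. Then $d(m)$ is an integer by invariance. Also $k\geq5d_0+13$, so $d(m)\geq(k-8)/5\geq d_0+1$.

Add the terms with $d(m)=d$ to the degree $d$ part of the Gromov--Witten potential. The resulting numbers satisfy (A1) and (A2), and they agree with the Gromov--Witten invariants in the stated range. Their potential satisfies the WDVV equations at $q=1$. By (A1), it then satisfies them with $q$ restored. $\Box$

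\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}}:
By Lemmas~\ref{lem:spectrum} and \ref{lem:systems} and Proposition~\ref{pro:normal}, the hypotheses of Proposition~\ref{pro:reduce} hold. For $F$ as in Proposition~\ref{pro:block}, let $\Phi[F]$ be the invariant germ of type $(\nabla,1)$ which corresponds to $\Phi_F$.

In any admissible system, $\sigma\circ\sigma=\sigma^2$ at the origin, because $\deg\sigma^2<5$. By Proposition~\ref{pro:reduce} (1), its germ on $V_0$ has $e_1\circ e_1=e_2$ at the origin. So its series is $\Phi[F]$ for a unique $F$. In particular $\Phi^{\GW}=\Phi[F^{\GW}]$ for some $F^{\GW}$.

Suppose that $\widetilde F-F=c\,x_1^r+O(x_1^{r+1})$. By Proposition~\ref{pro:reduce} (2), $\Phi[\widetilde F]-\Phi[F]$ has order at least $r$. Since $P\sigma=e_1$, the same statement gives
\begin{equation}\label{eqn:triangular}
\Phi[\widetilde F](s\sigma)-\Phi[F](s\sigma)=c\,s^r+O(s^{r+1}).
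\end{equation}
By (A1), the coefficient of $s^8$ in $\Phi(s\sigma)$ is zero for every system. So every admissible system has
\[ F=F^{\GW}+\sum_{d\geq1}b_d\,x_1^{5d+8} \]
for some constants $b_d$. Conversely, by Lemma~\ref{lem:systems} (2), every choice of the $b_d$ gives an admissible system.

By (\ref{eqn:triangular}), the number $\langle\sigma,\ldots,\sigma\rangle_d$ of this system equals $(5d+8)!\,b_d$ plus a function of $b_1,\ldots,b_{d-1}$. So there is exactly one sequence $(b_d)$ for which these numbers are the given $N_d$. If $N_d$ is the Gromov--Witten invariant for $d\leq d_0$, then $b_1=\cdots=b_{d_0}=0$. In that case $\Phi[F]-\Phi^{\GW}$ has order at least $5d_0+13$, and Lemma~\ref{lem:systems} (2) gives the stated agreement.

The group $\mathrm{Aut}(\C)$ acts on admissible systems through their values on rational classes. If the $N_d$ are rational, uniqueness shows that the system is fixed by this group, so it is defined over $\mathbb{Q}$. The symplectic group of $H^{11}(X)$, acting trivially on even classes, preserves the cup product and the $2$-point numbers. So uniqueness also gives the invariance stated in Remark (2).

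Finally, take any finite set of Gromov--Witten invariants of $X$, and let $d_0$ be at least as large as all their degrees. Let $N_d$ be the Gromov--Witten invariant for $d\neq d_0+1$, and let $N_{d_0+1}$ be any other rational number. The resulting system takes the given values and is not the Gromov--Witten system. $\Box$

\begin{thebibliography}{KKPY}

\bibitem[Ba]{Ba} S. Barannikov, {\it Quantum periods I. Semi-infinite variations of Hodge structures}, Internat. Math. Res. Notices (2001), 1243--1264.

\bibitem[BM]{BM} A. Bayer and Yu. Manin, {\it (Semi)simple exercises in quantum cohomology}, The Fano Conference, Univ. Torino, 2004, 143--173.

\bibitem[Be]{Be} A. Bertram, {\it Quantum Schubert calculus}, Adv. Math. 128 (1997), 289--305.

\bibitem[Co]{Co} T. Coates, {\it The quantum Lefschetz principle for vector bundles as a map between Givental cones}, arXiv:1405.2893.

\bibitem[CG]{CG} T. Coates and A. Givental, {\it Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007), 15--53.

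\bibitem[Du]{Du} B. Dubrovin, {\it Geometry of 2D topological field theories}, Lecture Notes in Math. 1620, Springer, 1996, 120--348.

\bibitem[Gi]{Gi} A. Givental, {\it Symplectic geometry of Frobenius structures}, in Frobenius Manifolds, Aspects Math. E36, Vieweg, 2004, 91--112.

\bibitem[HM]{HM} C. Hertling and Yu. Manin, {\it Unfoldings of meromorphic connections and a construction of Frobenius manifolds}, in Frobenius Manifolds, Aspects Math. E36, Vieweg, 2004, 113--144.

\bibitem[HYZZ]{HYZZ} T. Hinault, T. Y. Yu, C. Zhang and S. Zhang, {\it Decomposition and framing of F-bundles and applications to quantum cohomology}, arXiv:2411.02266.

\bibitem[Hu]{Hu} X. Hu, {\it Big quantum cohomology of Fano complete intersections}, arXiv:1501.03683.

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, {\it Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

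\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, {\it Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994), 525--562.

\bibitem[LT]{LT} X. Liu and G. Tian, {\it Virasoro constraints for quantum cohomology}, J. Differential Geom. 50 (1998), 537--590.

\bibitem[Ro]{Ro} M. Rose, {\it A reconstruction theorem for genus zero Gromov--Witten invariants of stacks}, Amer. J. Math. 130 (2008), 1427--1443.

\bibitem[ST]{ST} E. Segal and R. Thomas, {\it Quintic threefolds and Fano elevenfolds}, J. Reine Angew. Math. 743 (2018), 245--259.

\bibitem[SiT]{SiT} B. Siebert and G. Tian, {\it On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator}, Asian J. Math. 1 (1997), 679--695.

\end{thebibliography}

\end{document}
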